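# The logarithmic Picard variety in arbitrary dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Molcho and Wise constructed the logarithmic Picard group of a family of curves and left the higher-dimensional case open. We construct it for projective, vertical, saturated, log smooth morphisms of any relative dimension over any noetherian fs base. It has a log smooth cover and finite diagonal, it satisfies the valuative criterion, and its numerically trivial part is proper. When the classical Picard space is smooth along its zero section, which always holds in characteristic zero, its identity component is a log abelian variety. The main geometric input is a Hodge theorem for dual complexes, which we deduce from the Hodge index theorem.

## 1. Introduction

Log schemes are fine and saturated (fs), and sheaves are for the strict étale topology. A *point* $t$ is the spectrum of an algebraically closed field with an fs log structure, and $P_t$ is its characteristic monoid. Throughout, $S$ is noetherian and $f:X\to S$ is **projective, log smooth, saturated and vertical, with geometrically connected fibres of dimension $n\ge1$**. Projective semistable degenerations are examples. We do not assume that $S$ is reduced or that the fibres are smoothable.

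### Previous results

- For $n=1$, Molcho and Wise [MW] proved that $\mathbb G_{\log}$-torsors with *bounded monodromy* form a group with proper components, whose identity component is a log abelian variety. They name the higher-dimensional theory, including the right analogue of bounded monodromy, as open. In April 2026 it was still described as work in progress [D+, Remark 4.0.1].
- Olsson [Ol, Theorem 4.4] proved algebraicity for a class of semistable morphisms, with the log structure of the base held fixed. That functor is not proper.
- In the complex analytic category, Kajiwara, Kato and Nakayama [KKN1] constructed log Picard varieties under Hodge-theoretic hypotheses. These hypotheses hold over log smooth bases. Fujisawa and Nakayama verified them for bases of log rank at most one [FN1] and for semistable morphisms [FN2].
- Over a non-archimedean field, rigid Picard varieties were constructed in [HL]. Li [Li] proved that their identity components are proper when the reduction is projective. Achinger [Ac] obtained related results from a log hard Lefschetz theorem for $H^1$.

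### Definitions

For $T\to S$ there is an exact sequence on $X_T$,
$$0\to\mathcal N\to\mathcal M\to\mathcal R\to0,\qquad \mathcal M=M_{X_T}^{gp},\quad \mathcal N=(f^*M_T)^{gp}.$$
Let $\delta$ be its boundary map. A bar denotes the quotient by $\mathcal O^*$. We write torsors additively.

An $\mathcal M$-torsor on a fibre $X_t$ has **bounded monodromy** if a positive multiple of it comes from a line bundle on a log modification of $X_t$. Let $\operatorname{LogPic}$ be the sheaf on fs log schemes over $S$ associated with
$$T\mapsto\{\alpha\in H^1(X_T,\mathcal M):\text{ every geometric fibre of }\alpha\text{ has bounded monodromy}\}.$$
For curves this agrees with [MW], by Proposition 4.2.

Over a point $t$ with field $k$ and monoid $P$, put $H=\operatorname{Hom}(H^1(X_t,\mathbb Z),\mathbb Z)$. A splitting $M_t^{gp}=k^*\times P^{gp}$ decomposes an $\mathcal N$-torsor $\beta$ into a line bundle and a class $\bar\beta\in\operatorname{Hom}(H,P^{gp})$. Changing the splitting changes the line bundle by an element of $H^1(X_t,\mathbb Z)\otimes k^*$. So its Néron–Severi class $\operatorname{cl}(\beta)\in\operatorname{NS}(X_t)$ is well defined. Put
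$$E=H^0(X_t,\mathcal R),\qquad Y=\ker(\operatorname{cl}\circ\,\delta:E\to\operatorname{NS}(X_t)),\qquad \partial\omega=\overline{\delta\omega},\qquad \langle h,y\rangle=(\partial y)(h).$$
One may think of $E$ as the closed integral $1$-forms on the dual complex, and of $Y$ as the harmonic ones.

Let $\operatorname{LogPic}^0\subset\operatorname{LogPic}$ consist of the sections whose geometric fibres reduce to $\mathcal N$-torsors with $\operatorname{cl}=0$. Let $\operatorname{LogPic}^\tau$ consist of those for which each geometric fibre has a positive multiple in $\operatorname{LogPic}^0$.

### Results

**Theorem A.** *In any characteristic, the following hold.*

1. *The diagonal of $\operatorname{LogPic}$ is representable by finite morphisms. There is a representable, log smooth epimorphism $U\to\operatorname{LogPic}$ from a log scheme. For noetherian $T\to S$, the restriction of $\operatorname{LogPic}$ to strict $T$-schemes is an algebraic space locally of finite type.*
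2. *$\operatorname{LogPic}$ satisfies the valuative criterion for properness.*
3. *$\operatorname{LogPic}^\tau$ is open and closed in $\operatorname{LogPic}$ and is bounded. Hence it is proper over $S$.*
4. *For every point $t$, the group $\operatorname{LogPic}(t)/\operatorname{LogPic}^0(t)$ is finitely generated. The group $\operatorname{LogPic}^0(t)$ is the group of $t$-points of a polarizable log abelian variety with semiabelian part $\operatorname{Pic}^0(X_t)_{\rm red}$.*

As in [MW], "proper" means bounded, with finite diagonal, and satisfying the valuative criterion. The valuative criterion and boundedness are stated precisely in Theorem 5.2 and Proposition 7.3.

**Theorem B.** *Assume that*

(Sm) *$\operatorname{Pic}_{X/S}$ is smooth over $S$ along its zero section.*

*This holds if $S$ is a $\mathbb Q$-scheme, or if all $H^2(X_t,\mathcal O)$ vanish. Then $\operatorname{LogPic}^0$ is open and closed in $\operatorname{LogPic}$, and it is a log abelian variety in the sense of [KKN2]. On an étale neighbourhood of a geometric point $s$ there is an exact sequence*
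$$0\to\operatorname{Pic}^0_{X/S}\to\operatorname{LogPic}^0\to\operatorname{Hom}(H_s,\mathbb G_{\log}/\mathbb G_m)^{(Y_s)}\big/\partial Y_s\to0 .$$

The superscript $(Y)$ selects those $\mu$ such that, at every geometric point and for every $h$, there are $y,y'\in Y$ with $\langle h,y\rangle\le\mu(h)\le\langle h,y'\rangle$. Hypothesis (Sm) cannot be dropped: in characteristic $p$, the Picard scheme of a smooth variety can be non-reduced.

**Theorem C (tropical Hodge theorem).** *Over a point $t$, a very ample line bundle $L$ gives an injection $\phi:Y\to H$ with finite cokernel such that*
$$\langle\phi(y),y'\rangle=\sum_Z (L^{n-1}\cdot\overline Z)\;y(Z)\,y'(Z)\;\ell(Z).$$
*Here $Z$ runs over the strata of $X_t$ of codimension one, $\ell(Z)\in P\smallsetminus0$ is the smoothing parameter of $Z$, and $y(Z),y'(Z)$ are the slopes along $Z$ in a common local orientation. Consequently $u\partial:Y_{\mathbb R}\to H^1(X_t,\mathbb R)$ is an isomorphism for every $u:P\to\mathbb R_{\ge0}$ with $u^{-1}(0)=0$.*

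**Corollary D.** *Suppose that $S$ is log regular and that (Sm) holds. Let $S^\circ$ be the locus where the log structure is trivial. The restriction of $\operatorname{LogPic}^0$ to strict $S$-schemes is a smooth group algebraic space with the Néron mapping property for $\operatorname{Pic}^0_{X_{S^\circ}/S^\circ}$. Its component group at $s$ is $\operatorname{Hom}(H_s,P_s^{gp})^{(Y_s)}/Y_s$.*

For curves, Corollary D is due to [HMOP]. We do not claim that components outside $\operatorname{LogPic}^\tau$ are quasi-compact, and we construct polarizations only on fibres.

## 2. Preliminaries

### Local structure

Let $x$ be a geometric point of $X_T$ over $t$. Put $P=P_t$, $Q=\overline M_{X_T,x}$ and $\sigma_x=\operatorname{Hom}(Q,\mathbb R_{\ge0})$. We use these standard facts ([Og, I.4 and IV.3], [Ts]).

- The group $\mathcal R_x=Q^{gp}/P^{gp}$ is free. The ring $\mathbb Z[Q]$ is free over $\mathbb Z[P]$, with a basis of monomials. Étale locally at $x$, the scheme $X_T$ is smooth over $T\otimes_{\mathbb Z[P]}\mathbb Z[Q]$.
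- The underlying scheme of $X_T$ and the sheaf $\mathcal R$ commute with all base changes. The fibres are reduced and Cohen–Macaulay.
- The *strata* of $X_t$ are the connected components of the loci where $\mathcal R$ has constant rank. They are smooth, of codimension equal to that rank. Along a stratum $Z$ of codimension one, $X_t$ is étale locally smooth over a node of a log curve, of length $\ell(Z)$.

Call $u:P\to\mathbb N$ *local* if $u^{-1}(0)=0$. By verticality, the fibre of $\sigma_x$ over a local $u$ is a bounded polytope with cotangent space $\mathcal R_x\otimes\mathbb R$. Its edges correspond to the local branches of codimension-one strata. The edge directions of a polytope span its tangent space. Therefore:

**(2.1)** A section of $\mathcal R$ on $X_t$ that vanishes on the strata of codimension one is zero.

### Étale sheaves

**(BC)** For a proper morphism, the direct image of a sheaf of sets commutes with base change [SGA4, XII 5.1]. In particular, a section of a torsor under $\mathcal R$, $\overline{\mathcal M}$ or $\overline{\mathcal N}$ on a geometric fibre extends over an étale neighbourhood, uniquely after shrinking.

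**(FG)** On a normal noetherian scheme, a torsion-free constant sheaf has no $H^1$. A torsion-free constructible $\mathbb Z$-sheaf $A$ on $X_t$ embeds in a finite sum $A'=\bigoplus\nu_{i*}\mathbb Z$, with each $\nu_i$ finite with normal source. Thus $H^1(A)=\operatorname{coker}(H^0(A')\to H^0(A'/A))$ is finitely generated. A similar embedding [SGA4, IX 2.14] and Stein factorization show that $f_*$ preserves constructible $\mathbb Z$-sheaves.

It follows that $H$, $E$ and $Y$ are unchanged by extension of points $t'\to t$. So is the existence of a reduction with $\operatorname{cl}=0$, because reductions to $\mathcal N$ are sections of an $\mathcal R$-torsor.

Let $U$ be a noetherian log scheme with chart $Q$. For $z\in U$, let $F(z)\subset Q$ be the face of elements invertible at $z$. A sheaf on $U$ is *combinatorial* if it is pulled back from the poset of faces. Such a sheaf is given by groups $A_F$ and maps $A_F\to A_{F'}$ for $F\subset F'$.

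**Lemma 2.1.** *Suppose that $w\in U$ lies in the closure of every connected component of every nonempty level set of $z\mapsto F(z)$. Then $H^0(U,A)=A_{F(w)}$ for every combinatorial sheaf $A$.*

*Proof.* A section is constant on each such component, and its value there is the image of its germ at $w$. Conversely $F(w)\subset F(z)$ for all $z$, so every germ at $w$ defines a section. ∎

Every geometric point has a cofinal system of such neighbourhoods: delete the closures of the finitely many components that violate the hypothesis.

### Log modifications

Let $\pi:X'\to X_t$ be a log modification. Its fibre over $x$ is the fibre, over the fixed point, of the toric modification given by a subdivision of $\sigma_x$. By (BC), $(\pi_*\overline{\mathcal M}_{X'})_x$ is the group of continuous functions on $\sigma_x$ that are integral linear on each cone of the subdivision. Each interior wall gives a complete curve in the fibre. The line bundle associated with such a function has degree zero on this curve exactly when the function does not bend along the wall.

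Barycentric subdivision is compatible with faces and automorphisms of cones. It defines a projective log modification with simplicial cones [ACMW, §4].

### Picard spaces

We use the following facts from [SGA6, XIII] and [Kl]. The functor $\operatorname{Pic}_{X/S}$ is a quasi-separated algebraic space, locally of finite type. Multiplication by $m\neq0$ on it is of finite type. The fibrewise numerically trivial classes form the open subgroup $\operatorname{Pic}^\tau$, which is of finite type. Each $\operatorname{NS}(X_t)$ is finitely generated, and its torsion consists of the numerically trivial classes. Under (Sm), $\operatorname{Pic}^0$ is open and smooth.

The **Hodge index theorem** states the following. Let $L$ be ample on an integral projective variety of dimension $n\ge2$, and let $D$ be a line bundle with $D\cdot L^{n-1}=0$. Then $D^2\cdot L^{n-2}\le0$, with equality only if $D$ is numerically trivial.

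Let $\bar\alpha$ be a torsor under $\overline{\mathcal M}$ or $\overline{\mathcal N}$ on $X_T$. Its lifts to $\mathcal M$, respectively $\mathcal N$, form a $\mathbb G_m$-gerbe. Let $\operatorname{Pic}^{\bar\alpha}$ be the sheaf of isomorphism classes of lifts on strict $T$-schemes.

This sheaf is an algebraic space locally of finite presentation. Indeed, Weil restriction along a proper flat morphism of finite presentation preserves quasi-separated algebraic stacks that are locally of finite presentation and have affine stabilizers [HR, Theorem 1.3]. Apply this to the gerbe, and rigidify along a local section of $f$ to remove automorphisms.

### Linear sections

**Lemma 2.2.** *Étale locally on $S$, there are $n-1$ sections of a very ample $L$ that cut out a proper vertical log curve $C\subset X$ with the following properties.*

1. *Each $C_t$ is connected, avoids the strata of codimension at least two, and meets every other stratum.*
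2. *The map $H^1(X_t,\mathbb Z/l)\to H^1(C_t,\mathbb Z/l)$ is injective for every prime $l$.*
3. *If $\Gamma$ is the dual graph of $C_t$, the natural map $\iota:H_1(\Gamma)\to H$ is surjective.*

*Proof.* By Bertini's theorem, choose the sections transverse to all strata of one geometric fibre. The stratum through $x$ is the fibre through $x$ of the smooth map to the local model. So $C$ is also smooth over the local model, and it is a log curve along that fibre. By properness, after shrinking $S$, it is a log curve avoiding the closed locus where $\operatorname{rank}\mathcal R\ge2$. It meets the other strata by ampleness.

A hyperplane section of a connected projective Cohen–Macaulay scheme of dimension at least two is connected. Apply this repeatedly to connected finite étale covers of $X_t$: they stay connected over $C_t$. This proves (1) and (2). Hence the map of lattices $H^1(X_t,\mathbb Z)\to H^1(C_t,\mathbb Z)$ is injective modulo every prime, which gives (3). ∎

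## 3. The tropical Hodge theorem

In this section we work over a point and write $X$ for $X_t$. Fix a splitting of $M_t^{gp}$ and write $\delta\omega=(c(\omega),\partial\omega)$, where $c(\omega)$ is a line bundle.

First consider the curve $C$. A node $e$ has branches $p,p'$ with local equation $x_px_{p'}=t_e\in M_t$. A section $\omega\in H^0(C,\mathcal R)$ is an integer function on branches with $\omega(p')=-\omega(p)$. Its germ at $e$ is the class of $x_p^{\omega(p)}$. On the normalization, $c(\omega)$ becomes $\mathcal O(-D_\omega)$, where $D_\omega=\sum_p\omega(p)\,p$. Hence $Y(C)=H_1(\Gamma)=H(C)$. By [MW, §3.4],
$$(\partial\omega)(\gamma)=(\gamma,\omega):=\sum_e\gamma(p)\,\omega(p)\,\ell(e).$$

*Proof of Theorem C.* Restriction gives a map $r:Y\to H_1(\Gamma)$, which is injective by (2.1). By functoriality,
$$\langle\iota\gamma,y\rangle=(\gamma,ry).\tag{3.1}$$
Put $\phi=\iota r$. The curve $C$ meets $Z$ in $L^{n-1}\cdot\overline Z$ points, so (3.1) gives the stated formula. The formula shows that $u\langle\phi(y),y'\rangle$ is positive definite. Thus $\phi$ and $u\partial$ are injective.

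It remains to prove $\operatorname{rank}Y\ge\operatorname{rank}H$. After extending the point we may assume $P=\mathbb N$. We show that $\partial:Y_{\mathbb Q}\to H^1(X,\mathbb Q)$ is surjective.

*Step 1: for every $\omega\in E$, the cycle class $c_1(c(\omega))\cap[X]$ is zero.* The bundle $c(\omega)$ is canonically trivial on the open strata, where $\mathcal R=0$. Along the two branches $p,p'$ at a stratum of codimension one, this trivialization has orders $-\omega(p)$ and $-\omega(p')$. These sum to zero, so its divisor is zero as a cycle on $X$. For $n\ge2$, summing over the irreducible components $X_v$, we obtain
$$\sum_v c(\omega)^2\cdot L^{n-2}\cdot X_v=0.\tag{3.2}$$

*Step 2: the case where all cones $\sigma_x$ are simplicial.* Let $\nu:X^\nu\to X$ be the normalization and $V$ its set of components. An affine function on a simplex is freely determined by its values at the vertices. So $\overline{\mathcal M}_{\mathbb Q}\cong\nu_*\mathbb Q$, and this sheaf has no $H^1$. We get an exact sequence
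$$\mathbb Q^V\xrightarrow{d}E_{\mathbb Q}\xrightarrow{\partial}H^1(X,\mathbb Q)\to0 .$$
Define $\Delta:E_{\mathbb Q}\to\mathbb Q^V$ by
$$\Delta(\omega)_v=c(\omega)\cdot L^{n-1}\cdot X_v=\deg c(\omega)|_{C\cap X_v}.$$
By Step 1, $\Delta$ takes values in the vectors with sum zero. Computing on $C$ gives
$$\sum_v g(v)\,\Delta(dg)_v=\sum_{e}dg(p)^2\,\ell(e).$$
Since $C$ is connected and meets every open stratum, the kernel of $\Delta d$ consists of the constants. Its image is therefore the whole space of vectors with sum zero.

Thus every class in $H^1(X,\mathbb Q)$ equals $\partial\omega$ for some $\omega$ with $\Delta(\omega)=0$. If $n=1$, this says that $c(\omega)$ is numerically trivial. If $n\geq2$, the Hodge index theorem makes each term of (3.2) nonpositive. So each term vanishes, and $c(\omega)$ is numerically trivial on every $X_v$. In both cases $\omega\in Y_{\mathbb Q}$.

*Step 3: the general case.* Let $\pi:X'\to X$ be the barycentric subdivision. After a base change $\mathbb N\xrightarrow{m}\mathbb N$, all vertices of its polytopes are integral, so $X'$ is saturated over the point [Ts, I.4]. This base change does not affect $Y$ or $H$, and Step 2 now applies to $X'$.

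Let $h\in H^1(X,\mathbb Q)$, and choose $\omega'\in Y(X')_{\mathbb Q}$ with $\partial\omega'=\pi^*h$. Near a geometric point $x\in X$ the class $h$ is trivial. There $\omega'=dg$ for a section $g$ of $\pi_*\overline{\mathcal M}_{X',\mathbb Q}$, that is, for a conewise linear function on $\sigma_x$. The bundle $c(\omega')$ has degree zero on the curve of each interior wall. So $g$ is linear.

Hence $\omega'$ is locally, and therefore globally, the pullback of a unique $\omega\in E_{\mathbb Q}$. Since $\pi$ is proper and surjective, $c(\omega)$ is numerically trivial. Since $\pi$ has connected fibres, $\pi^*$ is injective on $H^1(-,\mathbb Q)$. Therefore $\partial\omega=h$. ∎

The passage from $\Delta(\omega)=0$ to numerical triviality is analogous to Siu's Bochner argument that harmonic maps from Kähler manifolds are pluriharmonic.

**Corollary 3.1.** *For every $T\to S$ we have $f_*\mathcal M=M_T^{gp}$, and $\delta:f_*\mathcal R\to R^1f_*\mathcal N$ is injective.*

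*Proof.* If $\delta\omega=0$, then on each fibre $\omega\in Y$ and $\partial\omega=0$, so $\omega=0$. Hence $f_*\mathcal M=f_*\mathcal N$. This equals $M_T^{gp}$ because $f$ is proper and flat with reduced connected fibres. ∎

Étale locally, $f$ has a section through the open strata. Where it does, the corollary identifies sections of $\operatorname{LogPic}$ with torsors rigidified along that section. Rigidified torsors have no automorphisms.

**Remark.** Theorem C fails if $f$ is only proper. Blow up a point of $\mathbb P^2$, and glue the exceptional curve to a line disjoint from it. The two normal bundles are dual, so this degenerate Hopf surface has a semistable log structure. Here $H=E=\mathbb Z$. The generator of $E$ gives the difference of the two curves, which is not numerically trivial. So $Y=0$.

## 4. Bounded monodromy

On an fs log scheme, let $\mathcal F$ be the sheaf whose stalk at $x$ is the space of *all* functions $\operatorname{Hom}(\overline M_x,\mathbb N)\to\mathbb Q$. Generization is restriction to a face. This sheaf is combinatorial in each chart and contains $\overline{\mathcal M}$. It is functorial, and it commutes with strict pullback.

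Over a point with monoid $P$, and for $u:P\to\mathbb N$, let $\mathcal F_u$ be the quotient of $\mathcal F$ obtained by restricting functions to the homomorphisms that extend $u$. Lemma 2.1 gives $\mathcal F=\prod_u\mathcal F_u$ on $X_t$.

**Lemma 4.1.** *For an $\mathcal M$-torsor $\alpha$ on $X_t$, the following are equivalent:*

1. *$\alpha$ has bounded monodromy;*
2. *the $\mathcal F$-torsor induced by $\bar\alpha$ is trivial;*
3. *the $\mathcal F_u$-torsor induced by $\bar\alpha$ is trivial for every $u$.*

*Moreover, $H^1(X_t,\mathcal F_u)=0$ if $u$ is local, and $H^1(W,\mathcal F)=0$ if $W$ is noetherian and log regular.*

*Proof.* Conditions (2) and (3) are equivalent by the product decomposition. If a multiple of $\bar\alpha$ is trivial on a modification $\pi:X'\to X_t$, then it dies in $H^1(X_t,\pi_*\overline{\mathcal M}_{X'})$. We have $\pi_*\overline{\mathcal M}_{X'}\subset\mathcal F$, and $\mathcal F$ is a sheaf of $\mathbb Q$-vector spaces. So (1) implies (2).

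Conversely, let $\pi$ be the barycentric subdivision. Send a function to the conewise linear function with the same values at the barycentres. This defines a homomorphism $\mathcal F\to\pi_*\overline{\mathcal M}_{X',\mathbb Q}$ that is the natural map on $\overline{\mathcal M}$. So (2) makes $\pi^*\bar\alpha$ torsion, which is (1).

For the last assertions, sort homomorphisms $Q\to\mathbb N$ by the face on which they vanish. In both cases, each face that occurs corresponds to exactly one generic point of a stratum of the strict localization. So the sheaf is a finite sum $\bigoplus_\xi i_{\xi*}A_\xi$ over the generic points $\xi$ of the strata, with each $A_\xi$ a sheaf of $\mathbb Q$-vector spaces. Finally $H^1(i_{\xi*}A_\xi)\subset H^1(\xi,A_\xi)=0$. ∎

We call a torsor under $\overline{\mathcal M}$, $\overline{\mathcal N}$ or $\mathcal N$ *bounded* if its induced $\mathcal F$-torsor is trivial on all geometric fibres. This is stable under every base change. By (BC), it is an open condition on $T$, and it is equivalent to triviality of the $\mathcal F$-torsor locally on $T$.

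Thus the sheaf of bounded classes in $R^1f_*\overline{\mathcal M}$ is
$$\mathcal T=\operatorname{coker}\big(f_*\mathcal F\to f_*(\mathcal F/\overline{\mathcal M})\big).\tag{4.1}$$
By (BC), **$\mathcal T$ commutes with strict base change**, although $R^1f_*\overline{\mathcal M}$ does not. In particular, a bounded $\overline{\mathcal M}$-torsor on a geometric fibre extends over an étale neighbourhood. The same holds for a bounded $\overline{\mathcal N}$-torsor, because its reduction of structure group extends by (BC).

It also follows that $\operatorname{LogPic}$ commutes with cofiltered limits of affine log schemes with strict transition maps. So we may work with noetherian test schemes $T$.

**Proposition 4.2.** *Over a point, the following are equivalent for $\mu\in H^1(X_t,\overline{\mathcal N})=\operatorname{Hom}(H,P^{gp})$:*

1. *$\mu$ is bounded;*
2. *$\mu\in\operatorname{Hom}(H,P^{gp})^{(Y)}$;*
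3. *$u\mu\in u\partial(Y_{\mathbb Q})$ for every $u:P\to\mathbb N$.*

*Proof.* (1)⇒(2). Let $\gamma\in H_1(\Gamma)$, and suppose that $u$ kills $(\gamma,\gamma)$. Let $C'$ be the normalization of $C$ at the nodes with $u(\ell(e))>0$. Then $\gamma$ is a cycle in the graph of $C'$. On $C'$, evaluation at vertices maps the pullback of $\mathcal F_u$ to the constant sheaf $\mathbb Q$, and this map restricts to $u$ on $P^{gp}$. So $u\mu$ is trivial on $C'$, and $u\mu(\iota\gamma)=0$.

This holds for all such $u$. So $\mu(\iota\gamma)$ lies in the group of the face generated by $(\gamma,\gamma)$. Equivalently, for some $m$,
$$-m(\gamma,\gamma)\le\mu(\iota\gamma)\le m(\gamma,\gamma).\tag{4.2}$$
Given $h\in H$, Theorem C provides $y$ and $N>0$ with $\phi(y)=Nh$. Take $\gamma=ry$ and divide by $N$. This gives $\langle h,-my\rangle\le\mu(h)\le\langle h,my\rangle$.

(2)⇒(3). The subspace $u\partial(Y_{\mathbb Q})$ is the annihilator of $\{h:u\langle h,Y\rangle=0\}$. By (2), $u\mu$ kills this set.

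(3)⇒(1). The $\mathcal F_u$-torsor induced by $\mu$ depends only on $u\mu$. Each $\partial y$ induces the trivial $\overline{\mathcal M}$-torsor. ∎

For a curve, (4.2) is the condition of Molcho and Wise. So the two definitions agree.

## 5. The valuative criterion

A *log trait* is a log scheme $T=\operatorname{Spec}\mathcal O_K$ over $S$, where $\mathcal O_K$ is a complete discrete valuation ring with algebraically closed residue field. Write $s$ and $\eta$ for its closed and generic points, $P=P_s$, and $j:X_\eta\to X_T$.

Call $T$ *standard* if the face of $P$ that is invertible at $\eta$ is $\mathbb N\varpi$, with $\varpi$ a uniformizer. A *refinement* of a log trait $T$ is a morphism $T'\to T$ from a standard log trait that is the identity on schemes and an isomorphism over $\eta$. Refinements exist and form a cofiltered system. To obtain them, adjoin to the image of $M_T$ in $M_\eta$ a uniformizer and finitely many elements whose images in $K$ lie in $\mathcal O_K$, and saturate. Their limit carries the maximal extension of $M_\eta$, which is the log structure used in the valuative criterion of [MW].

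We need the following facts about a strictly local log regular scheme $W$, with characteristic monoid $F$ at the closed point and trivial locus $W^\circ$.

**(LR)** The scheme $W$ is normal, and $\mathcal O^*(W^\circ)=\mathcal O^*(W)\times F^{gp}$ [Ka, 4.1 and 11.6]. Its class group is generated by the boundary divisors (Gabber–Ramero; see [Is]). Hence $\operatorname{Pic}(W^\circ)=0$.

**Lemma 5.1.** *Let $T$ be standard. Then $j_*\mathcal M_\eta=\mathcal M$ and $R^1j_*\mathcal M_\eta=R^1j_*\mathcal N_\eta=0$. For $x\in X_s$, the stalk $(j_*\mathcal F_\eta)_x$ is the space of functions on $\{v:Q\to\mathbb N\mid v(\varpi)=0\}$.*

*Proof.* Let $U$ be the strict localization of $X_T$ at $x$. It is a strict localization of a scheme smooth over $\mathcal O_K\otimes_{\mathbb Z[P]}\mathbb Z[Q]$, where $P\smallsetminus\mathbb N\varpi$ maps to zero in $\mathcal O_K$.

Consider the faces $F\subset Q$ with $F\cap P=\mathbb N\varpi$. The smallest is the face $F_0$ generated by $\varpi$. Let $U_F\subset U$ be defined by the monomials outside $F$. It is a strict localization of a scheme smooth over $\mathcal O_K\otimes_{\mathbb Z[\mathbb N\varpi]}\mathbb Z[F]$. Since $F^{gp}/\mathbb Z\varpi$ is torsion-free, $U_F$ is log regular for the chart $F$.

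The ideals of the $U_F$ come from subsets of a monomial $\mathcal O_K$-basis of the local model. So they generate a distributive lattice, and $U_F\cap U_{F'}=U_{F\cap F'}$ as schemes. Their intersection is zero, because $U$ is flat over $\mathcal O_K$ with reduced generic fibre.

The level sets of $U_\eta$ are dense open subsets of the integral schemes $U_{F,\eta}$, all of which contain the generic point of $U_{F_0}$. By Lemma 2.1, a combinatorial sheaf $A$ on $U_\eta$, or on any $U_{F,\eta}$, has $H^0(A)=A_{F_0}$. This proves the assertion about $\mathcal F$.

It also shows that $H^0$ is exact on combinatorial sheaves. If $A$ is torsion-free, embed it in the sum over $F$ of the constant sheaves $A_F$ on the normal schemes $U_{F,\eta}$. That sum has no $H^1$. Hence $H^1(U_\eta,A)=0$.

Next we claim that every nonempty union $W$ of schemes $U_F$ satisfies
$$\mathcal O^*(W_\eta)=\mathcal O^*(W)\times F_0^{gp},\qquad \operatorname{Pic}(W_\eta)=0.\tag{5.1}$$
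Suppose first that $W=U_F$. The Cartier divisors on $W_\eta$ supported on the boundary are the sections of $\overline M_W^{gp}$ on $W_\eta$. These form the group $F^{gp}/F_0^{gp}$. So all of them are principal, and a monomial has trivial divisor exactly when it lies in $F_0^{gp}$. Now (LR) gives (5.1).

Otherwise write $W=W_1\cup W_2$, where $W_1$, $W_2$ and $W_1\cap W_2$ are smaller nonempty unions. Use the sequence
$$1\to\mathcal O_W^*\to\mathcal O^*_{W_1}\times\mathcal O^*_{W_2}\to\mathcal O^*_{W_1\cap W_2}\to1.$$
Units lift along surjections of local rings. So, by induction, the right-hand map is surjective on sections over the generic fibre. The cohomology sequence gives (5.1) for $W$.

Take $W=U$ and use the sequences $1\to\mathcal O^*\to\mathcal M\to\overline{\mathcal M}\to0$ and $1\to\mathcal O^*\to\mathcal N\to\overline{\mathcal N}\to0$. Both $H^1(U_\eta,\mathcal M)$ and $H^1(U_\eta,\mathcal N)$ vanish. The group $\mathcal M(U_\eta)$ is an extension of $Q^{gp}/F_0^{gp}$ by $\mathcal O^*(U)\times F_0^{gp}$. So the natural map to it from $\mathcal M(U)=\mathcal O^*(U)\times Q^{gp}$ is bijective. ∎

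**Theorem 5.2 (Theorem A(2)).** *For every log trait $T$, the map*
$$\varinjlim_{T'}\operatorname{LogPic}(T')\to\operatorname{LogPic}(\eta),$$
*where $T'$ runs over the refinements of $T$, is bijective.*

*Proof.* We may assume that $T$ is standard. By Lemma 5.1, restriction is an equivalence from $\mathcal M$-torsors on $X_T$ to $\mathcal M$-torsors on $X_\eta$. It remains to show that if $\alpha_\eta$ is bounded, then its extension $\alpha$ becomes bounded on a refinement.

Let $P'$ be obtained from $P$ by adjoining $q-\varpi$ for each generator $q\notin\mathbb N\varpi$ and saturating. This defines a refinement $T'$. We check condition (3) of Lemma 4.1 for $u:P'\to\mathbb N$.

If $u(\varpi)>0$, then $u|_P$ is local. So the $\mathcal F_{u|_P}$-torsor is trivial, and hence so is the $\mathcal F_u$-torsor.

If $u(\varpi)=0$, then by Lemma 5.1 the map $\mathcal F\to\mathcal F_u$ factors through $j_*\mathcal F_\eta$. We have injections
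$$H^1(X_{T'},j_*\mathcal F_\eta)\hookrightarrow H^1(X_\eta,\mathcal F)\hookrightarrow H^1(X_{\bar\eta},\mathcal F).$$
The second holds because $\mathcal F$ is a sheaf of $\mathbb Q$-vector spaces. The class of $\alpha$ vanishes in the last group, so its $\mathcal F_u$-torsor is trivial. ∎

## 6. Proof of Theorem A(1)

### Strict test schemes

By (4.1), $\mathcal T$ is represented on strict $T$-schemes by an algebraic space étale over $T$. Étale locally on this space there is a universal torsor $\bar\alpha$. The fibre of $\operatorname{LogPic}\to\mathcal T$ over it is the quotient of $\operatorname{Pic}^{\bar\alpha}$ by the étale group $f_*\overline{\mathcal M}/\overline M_T^{gp}$. By Corollary 3.1 this group injects into $\operatorname{Pic}_{X_T/T}$, so it acts freely. The quotient is therefore an algebraic space locally of finite type.

### The diagonal

Let $\alpha\in\operatorname{LogPic}(T)$. We must represent the condition $\alpha=0$ by a log scheme finite over $T$. Working locally, choose $C$ as in Lemma 2.2, and rigidify $\alpha$ along a section of the smooth locus of $C$.

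The logarithmic Picard group of a proper vertical log curve has diagonal representable by finite morphisms [MW, Theorem A]. So the condition $\alpha|_C=0$ is represented by a log scheme finite over $T$. Replace $T$ by it. Then $\alpha|_C$ has a unique rigidified trivialization $\theta_C$. We show that the condition $\alpha=0$ now defines a strict closed subscheme.

By (2.1), a section of $\overline{\mathcal M}$ on a fibre that vanishes on $C$ is zero. So $\bar\theta_C$ has at most one extension to a section of $\bar\alpha$. By (BC), the fibres on which it extends form an open set $T_1\subset T$, and there is an extension $\bar\theta$ over $T_1$. The lifts of $\bar\theta$ form a line bundle $\mathcal L$ on $X_{T_1}$ that induces $\alpha$. Let $Z\to T_1$ be the locus where the class of $\mathcal L$ in $\operatorname{Pic}$ vanishes, with the induced log structure. It is a monomorphism of finite type, and $\alpha_Z=0$.

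Conversely, let $T'\to T$ be any morphism, strict or not, such that $\alpha_{T'}$ has a rigidified trivialization $\theta'$. By uniqueness, $\theta'$ restricts to $\theta_C$. Let $t'$ be a geometric point of $T'$ over the geometric point $t$ of $T$.

The sheaf $\mathcal R$ commutes with all base changes. So the section of the $\mathcal R$-torsor defined by $\theta'$ descends from $X_{t'}$ to $X_t$. It reduces $\bar\alpha_t$ to a $P_t^{gp}$-torsor, and $\bar\theta_C$ trivializes that torsor on $C_t$. By Lemma 2.2, the torsor is trivial on $X_t$ and $\bar\theta_C$ extends. Thus $T'$ maps into $T_1$. By uniqueness $\bar\theta'=\bar\theta$, so $\theta'$ trivializes $\mathcal L_{T'}$. Hence $Z$ represents the condition $\alpha=0$.

Finally, suppose that a log trait over $T$ has its generic point in $Z$. By Lemma 5.1, $\alpha$ is trivial on a refinement, so the underlying trait maps to $Z$. Thus $Z\to T$ is a proper monomorphism, that is, a closed immersion.

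### The cover

Work locally on $S$, with a chart $P$. Consider the log schemes $T=S\otimes_{\mathbb Z[P]}\mathbb Z[P']$, where $P'\supset P$ is fs and $P'^{gp}=P^{gp}\oplus\mathbb Z^m$ for some $m$. They are log smooth over $S$. Every fs log scheme over $S$ locally has a strict map to one of them.

For each $T$, choose an étale cover $U_T$ of the algebraic space constructed above, with the log structure pulled back from $T$. Then $\coprod U_T\to\operatorname{LogPic}$ is an epimorphism. It is representable because the diagonal is.

To check log smoothness, let $Z\subset Z'$ be a strict square-zero extension of affine log schemes, with ideal $I$. Suppose given compatible maps $Z\to U_T$ and $Z'\to\operatorname{LogPic}$. Extend $Z\to T$ to $Z'$. Write $Z_T$ and $Z'_T$ for the same schemes with log structures pulled back from $T$.

The maps $\mathcal M_{Z'_T}\to\mathcal M_{Z_T}$ and $\mathcal M_{Z'}\to\mathcal M_Z$ are surjective with the same kernel $1+I\mathcal O_X$. So torsors on $X_{Z_T}$ and $X_{Z'}$ that are identified on $X_Z$ glue to a torsor on $X_{Z'_T}$. It is bounded, since boundedness depends only on the geometric fibres. It is a point of the algebraic space, and it lifts to $U_T$ by étaleness. ∎

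## 7. Proof of Theorem A(3)

The next two lemmas rest on the same observation: in a finitely generated abelian group, an element divisible by every integer is zero.

**Lemma 7.1.** *Let $\beta$ be an $\mathcal N$-torsor on $X_T$ with $\operatorname{cl}(\beta_t)=0$. Then $\operatorname{cl}(\beta)$ is torsion on a neighbourhood of $t$. Under (Sm), it is zero on a neighbourhood of $t$.*

*Proof.* Étale locally on the strata of $T$, the log structure splits, and there the conditions are open. So the loci in question are constructible, and it suffices to treat generizations of $t$. We may assume that $T$ is complete local with algebraically closed residue field, with chart $P=P_t$.

For $m\geq 1$, let $T_m=T\otimes_{\mathbb Z[P]}\mathbb Z[\frac1mP]$. It is complete local, and it is finite and surjective over $T$. On $X_{T_m}$ we have $\bar\beta=m\mu$ for some $\overline{\mathcal N}$-torsor $\mu$.

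Over the artinian quotients of $T_m$, the chart splits $\mathcal N\to\overline{\mathcal N}$. This gives compatible lifts of $\mu$ with $\operatorname{cl}=0$. Since $\operatorname{Pic}^\mu$ is an algebraic space, they come from a lift $\beta_m$ over $T_m$.

Now $\beta-m\beta_m$ is a line bundle that is algebraically trivial on the closed fibre. So it lies in $\operatorname{Pic}^\tau$, and under (Sm) it lies in $\operatorname{Pic}^0$. Hence, at every geometric point of $T$, the class $\operatorname{cl}(\beta)$ is divisible by every $m$ in $\operatorname{NS}/\text{torsion}$. Under (Sm), the same holds in $\operatorname{NS}$. ∎

**Lemma 7.2.** *Let $T$ be a standard log trait.*

1. *Every $\mathcal N$-torsor $\beta$ on $X_\eta$ with $\operatorname{cl}(\beta_{\bar\eta})=0$ extends to an $\mathcal N$-torsor on $X_T$ with $\operatorname{cl}=0$ at $s$.*
2. *Every $y\in H^0(X_\eta,\mathcal R)$ that lies in $Y_{\bar\eta}$ is the generization of an element of $Y_s$.*

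*Proof.* (1) Let $\mathcal R_0\subset\mathcal R$ be the subsheaf of sections supported on $X_s$. By Lemma 5.1, $j_*\beta$ is a torsor under $j_*\mathcal N_\eta$, and $j_*\mathcal N_\eta/\mathcal N=\mathcal R_0$. So the obstruction to extending $\beta$ is a class
$$o_1(\beta)\in H^1(X_s,\mathcal R_0).$$
If it vanishes, the obstruction to an extension with $\operatorname{cl}=0$ is a class
$$o_2(\beta)\in\operatorname{NS}(X_s)/\operatorname{cl}\delta\big(H^0(X_s,\mathcal R_0)\big).$$
Both classes are additive in $\beta$, and both groups are finitely generated. The groups and classes are unchanged under a morphism of standard log traits that is finite and surjective on schemes.

Split $M_\eta^{gp}$ and write $\beta=(\mathcal L,\bar\beta)$. The scheme $X_{\bar\eta}$ is $S_2$ and nodal in codimension one, so it is seminormal. Therefore $\operatorname{Pic}^0(X_{\bar\eta})_{\rm red}$ is semiabelian [Ge], and its group of points is divisible. Given $m$, make a finite extension of $K$ and replace $P_\eta$ by $\frac1mP_\eta$. Then $\beta=m\beta'$ with $\operatorname{cl}(\beta')=0$, and the new generic point extends to a standard log trait over $T$.

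So $o_1(\beta)$ is divisible by every $m$, and it vanishes. This applies equally to each $\beta'$. Hence $o_2(\beta)=m\,o_2(\beta')$ for every $m$, and $o_2(\beta)$ vanishes too.

(2) Extend $\delta y$ to a torsor $\tilde\beta$ as in (1). Its induced $\mathcal M$-torsor has a trivialization on $X_\eta$ that corresponds to $y$. By Lemma 5.1 this trivialization extends. So $\tilde\beta=\delta\omega$ for some $\omega\in H^0(X_T,\mathcal R)$ extending $y$, and $\omega_s\in Y_s$. ∎

A reduction to $\mathcal N$ on a fibre extends to a neighbourhood by (BC). So Lemma 7.1 shows that $\operatorname{LogPic}^\tau$ is open in $\operatorname{LogPic}$, and that $\operatorname{LogPic}^0$ is open under (Sm).

Every specialization in a noetherian $T$ is realized by a standard log trait, over which a given reduction on the geometric generic fibre may be assumed to be defined. Lemma 7.2(1) and the uniqueness in Lemma 5.1 show that both subgroups are stable under specialization. **So $\operatorname{LogPic}^\tau$ is open and closed, and under (Sm) so is $\operatorname{LogPic}^0$.**

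**Proposition 7.3 (boundedness).** *There is a log scheme $U$ of finite type over $S$ and a map $U\to\operatorname{LogPic}^\tau$ such that every point $t\to\operatorname{LogPic}^\tau$ lifts to $U$ after an extension of points $t'\to t$.*

*Proof.* It suffices to lift points with $P_t=\mathbb N$. By noetherian induction, we may replace $S$ by an integral scheme of finite type that dominates one of its components. We may also extract roots of the log structure. Spreading out from the geometric generic fibre, we arrange the following.

(a) $S$ is affine, and its log structure is $\mathcal O^*\times P$.

(b) The groups $E$, $H^1(X_t,\mathbb Z)$ and $H^1(X_t,\mathcal R)$ are independent of $t$, and their elements extend over $X$. For this, spread out the embeddings in (FG) and use constructibility.

(c) For some $N>0$, each torsion class $\rho\in H^1(X_t,\mathcal R)$ is induced by an $\overline{\mathcal M}$-torsor $\bar\alpha_\rho$ on $X$ with a trivialization of $N\bar\alpha_\rho$. Indeed, $\rho$ is the boundary of a section of $\frac1N\mathcal R/\mathcal R$. After replacing $P$ by $\frac1NP$, this sheaf equals $\frac1N\overline{\mathcal M}_{\rm old}/\overline{\mathcal M}_{\rm new}$, and we take the corresponding boundary.

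(d) Let $E^0=E\cap Y_{\mathbb Q}$, computed on the generic fibre. Then $c(E^0)$ is numerically trivial on all fibres. Moreover, there is $N'>0$ such that, if a line bundle $\mathcal L$ on a fibre has numerical class in $c(E_{\mathbb Q})$, then $N'\mathcal L$ has numerical class in $c(E)$. To see this, spread out finitely many curves whose degrees embed $E/E^0$ in a lattice, and note that $\mathcal L$ has integer degree on them.

We now build parameter spaces for the algebraic part and for the monodromy.

*The algebraic part.* Choose representatives $\omega_i$ of $E/NN'E$. Let
$$B_{\rho,i}=\{b\in\operatorname{Pic}^{\bar\alpha_\rho}: NN'b-c(\omega_i)\in\operatorname{Pic}^\tau\}.$$
This space is of finite type. Indeed, the gerbe of lifts of $\bar\alpha_\rho$ is torsion. By Gabber's theorem [CS, §4.2] it is the gerbe of a Brauer–Severi scheme $V\to X$. Pullback identifies $\operatorname{Pic}^{\bar\alpha_\rho}$ with the part of $\operatorname{Pic}_{V/S}$ having a fixed degree on the fibres of $V\to X$. Multiplication by $NN'$ on $\operatorname{Pic}_{V/S}$ is of finite type, and the claim follows. Each $B_{\rho,i}$ maps to $\operatorname{LogPic}^\tau$.

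*The monodromy.* Let $\Pi\subset E^0_{\mathbb R}$ be a closed fundamental parallelepiped for $E^0$. Let $\kappa\subset\operatorname{Hom}(P^{gp}\oplus H,\mathbb R)$ be the cone generated by the pairs $(u,u\partial y)$, where $u$ runs over generators of $\operatorname{Hom}(P,\mathbb N)$ and $y$ over the vertices of $\Pi$. It is rational polyhedral and strictly convex. By bilinearity it contains $(u,u\partial y)$ for all $u\ge0$ and all $y\in\Pi$.

Let $P'\subset P^{gp}\oplus H$ be its dual monoid, and put $S'=S\otimes_{\mathbb Z[P]}\mathbb Z[P']$. The map $H\to P'^{gp}$ defines an $\mathcal N$-torsor $\beta$ on $X_{S'}$ with $\operatorname{cl}=0$.

The image of a sum of positive semidefinite forms contains the image of each summand. So Theorem C shows that every $(u,\mu)\in\kappa$ has $\mu\in u\partial(Y_{\mathbb R})$. By Proposition 4.2, $\beta$ is bounded.

*Surjectivity.* Map $\coprod B_{\rho,i}\times_SS'$ to $\operatorname{LogPic}^\tau$ by $b+\beta$. Let $\alpha\in\operatorname{LogPic}^\tau(t)$, where $t$ has structure map $u:P\to P_t=\mathbb N$. Its image $\rho\in H^1(X_t,\mathcal R)$ is torsion. After splitting $M_t^{gp}$, we can therefore write
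$$\alpha=b+(0,\mu),\qquad b\in\operatorname{Pic}^{\bar\alpha_\rho}(t),\quad \mu\in H^1(X_t,\mathbb Z).$$
For $\omega\in E$, replacing $(b,\mu)$ by $(b+c(\omega),\mu+u\partial\omega)$ does not change $\alpha$.

A multiple of $\alpha$ lies in $\operatorname{LogPic}^0$, so the line bundle $Nb$ has numerical class in $c(E_{\mathbb Q})$. By (d), a suitable $\omega\in E$ moves $b$ into some $B_{\rho,i}$. By Theorem C, a further $\omega\in E^0$ moves $\mu$ into $u\partial(\Pi)$, and it keeps $b$ in $B_{\rho,i}$. Then $(u,\mu)\in\kappa$ defines a map $t\to S'$ along which $\beta$ pulls back to $(0,\mu)$. So an étale cover of $\coprod B_{\rho,i}\times_SS'$ of finite type is the required $U$. ∎

## 8. The log abelian variety

We recall the definitions of [KKN2]. Let $G$ be an extension of an abelian variety $B$ by a torus $\operatorname{Hom}(H,\mathbb G_m)$. Let $G_{\log}$ be its pushout to $\operatorname{Hom}(H,\mathbb G_{\log})$. A *log 1-motif* is a map $\delta:Y\to G_{\log}$ from a lattice. It induces a pairing $\langle\,,\rangle$ and a map $y\mapsto\bar y\in B$.

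For $h\in H$, the pushout $h_*G$ is a point of $B^\vee$. The element $\delta y$ gives a point $\chi_h(y)$ of $(h_*G)_{\log}$ over $\bar y$. With the signs of [FC], a *polarization* consists of a polarization $\lambda$ of $B$ and an injection $\phi:Y\to H$ with finite cokernel such that:

- $\phi(y)_*G=-\lambda(\bar y)$;
- $\chi_{\phi(y)}(y')$ is symmetric in $y,y'$, for the symmetry of the biextension attached to $\lambda$;
- $\langle\phi(y),y\rangle\in P\smallsetminus0$ for $y\neq0$.

A *log abelian variety* [KKN2, 4.1] is a sheaf $A$ with the following three properties.

**(i)** Each geometric fibre is $G_{\log}^{(Y)}/Y$ for a polarizable log 1-motif.

**(ii)** Étale locally, $A$ is an extension of $\operatorname{Hom}(H,\mathbb G_{\log}/\mathbb G_m)^{(Y)}/Y$ by a semiabelian scheme, for a pairing of lattices $H$ and $Y$. At each geometric point, the nondegenerate quotient of the pairing becomes symmetric and nonnegative under a map $\phi$ with finite cokernel.

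**(iii)** The diagonal is finite.

### The fibres

Over a point, let $G=\operatorname{Pic}^0(X_t)_{\rm red}$. Since $X_t$ is seminormal, $G$ is semiabelian with torus $H^1(X_t,\mathbb Z)\otimes\mathbb G_m$ [Ge]. So $G_{\log}(t)$ is the group of $\mathcal N$-torsors with $\operatorname{cl}=0$, and $\delta:Y\to G_{\log}$ is a log 1-motif.

**Proposition 8.1.** *This log 1-motif is polarizable.*

*Proof.* First consider the curve $C$, with the notation of §3. Here $B_C$ is the Jacobian of the normalization. A point of $(G_C)_{\log}$ is a bundle $\mathcal L\in B_C$ with logarithmic gluings $\theta_e:\mathcal L_p\to\mathcal L_{p'}$. For $\gamma\in H_1(\Gamma)$, its image in $(\gamma_*G_C)_{\log}$ is $\bigotimes_e\theta_e^{\gamma(p)}$. The fibre of $\gamma_*G_C$ at $\mathcal L$ is therefore
$$\bigotimes_p\mathcal L_p^{-\gamma(p)}=\langle\mathcal L,\mathcal O(-D_\gamma)\rangle_{\rm Del},$$
where the right side is the Deligne pairing. That pairing is the inverse of the biextension of the theta polarization $\lambda_C$. Since $\bar\gamma=\mathcal O(-D_\gamma)$, we get $\gamma_*G_C=-\lambda_C(\bar\gamma)$.

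For the torsor $\delta\omega$, the gluing is $x_p^{\omega(p)}\mapsto t_e^{\omega(p)}x_{p'}^{\omega(p')}$. Hence
$$\chi_\gamma(\omega)=\prod_e t_e^{\gamma(p)\omega(p)}\cdot\bigotimes_p\big(x_p^{\omega(p)}\big)^{\otimes-\gamma(p)} .$$
Under the symmetry of the Deligne pairing, this is symmetric in $\gamma$ and $\omega$ up to sign. So $(2\lambda_C,2\cdot\mathrm{id})$ is a polarization.

Restriction to $C$ is a morphism of log 1-motifs. It is given by $r$ on lattices, by $\iota$ on characters, and by a map $b:B\to B_C$. By Lemma 2.2(2), the kernel of $G\to G_C$ has no $l$-torsion for primes $l$ different from the characteristic. So this kernel is finite. The preimage in $G$ of the torus of $G_C$ is then affine, so $b$ also has finite kernel.

Thus $2b^\vee\lambda_Cb$ is a polarization of $B$. The pair $(2b^\vee\lambda_Cb,\,2\iota r)$ inherits the first two conditions from $C$. Theorem C gives positivity and the finiteness of the cokernel. ∎

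*Proof of Theorem A(4).* By Proposition 4.2, $\operatorname{LogPic}^0(t)=G_{\log}^{(Y)}(t)/Y$. The quotient $\operatorname{LogPic}(t)/\operatorname{LogPic}^0(t)$ maps to $H^1(X_t,\mathcal R)$, and the kernel embeds in $\operatorname{NS}(X_t)/\operatorname{cl}\delta(E)$. Both groups are finitely generated. ∎

### Proof of Theorem B

*When (Sm) holds.* If $H^2(X_t,\mathcal O)=0$, deformations of line bundles are unobstructed.

In characteristic zero, $X_t$ is étale locally smooth over a reduced union of toric orbit closures. So it is Du Bois [KK, Theorem 1.4]. By the theorem of Du Bois and Jarraud [Ko, §2.5], the sheaves $R^if_*\mathcal O$ are locally free and commute with base change. Let $(\Lambda,\mathfrak m)$ be an artinian local ring over $S$. The logarithm identifies the deformations of the trivial bundle over $\Lambda$ with $\mathfrak m\otimes_\Lambda H^1(X_\Lambda,\mathcal O)$. This functor preserves surjections, which proves (Sm).

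Now assume (Sm). Put $G=\operatorname{Pic}^0_{X/S}$ and $A=\operatorname{LogPic}^0$. We showed in §7 that $A$ is open and closed. Condition (iii) follows from Theorem A(1).

*Step 1: a presentation of $A$.* Define three sheaves:

- $\tilde A\subset R^1f_*\mathcal N$, the bounded classes with fibrewise $\operatorname{cl}=0$;
- $\mathcal V\subset R^1f_*\overline{\mathcal N}$, the bounded classes;
- $\mathcal Y=\delta^{-1}(\tilde A)\subset f_*\mathcal R$.

By Lemma 7.1, $\mathcal Y$ is a constructible sheaf on $S$ with stalks $Y_t$. By §4, the stalk of $\mathcal V$ at a geometric point $t$ of any $T$ is $\operatorname{Hom}(H_t,P_t^{gp})^{(Y_t)}$. By (BC), Lemma 7.1 and Corollary 3.1, we have $A=\tilde A/\mathcal Y$.

The kernel of $\tilde A\to\mathcal V$ is $G$. We claim that this map is surjective. Let $\mu$ be a bounded $\overline{\mathcal N}$-torsor on $X_T$, and let $t$ be a geometric point of $T$. Over the infinitesimal neighbourhoods of $t$, a chart identifies $\operatorname{Pic}^\mu$ with $\operatorname{Pic}$. By the local criterion for flatness, $\operatorname{Pic}^\mu\to T$ is smooth at the point corresponding to zero. An étale local section through that point is a lift of $\mu$ with $\operatorname{cl}=0$ at $t$. By Lemma 7.1 it has $\operatorname{cl}=0$ near $t$.

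The map $\partial:\mathcal Y\to\mathcal V$ is injective by Theorem C. We obtain exact sequences
$$0\to G\to\tilde A\to\mathcal V\to0,\qquad 0\to G\to A\to\mathcal V/\mathcal Y\to0.\tag{8.1}$$

*Step 2: $G$ is locally a semiabelian scheme.* It is smooth with semiabelian fibres. It is separated, because it is a subsheaf of $A$ and $A$ has finite diagonal. By the proof of Proposition 8.1, it is quasi-finite over $\operatorname{Pic}^0_{C/S}$, which is a scheme [BLR, 9.4/1]. A separated quasi-finite algebraic space over a scheme is a scheme.

*Step 3: condition (i).* Over a geometric point of $S$, there is a natural map $G_{\log}^{(Y)}\to\tilde A$. It is an isomorphism by (8.1) and the description of the stalks of $\mathcal V$. Now apply Proposition 8.1. (Under (Sm), these constructions can all be made over the separable closure of the residue field.)

*Step 4: condition (ii).* Fix a geometric point $s$ of $S$. By Lemma 7.2(2), the generization maps of $\mathcal Y$ are surjective. Since $\mathcal Y$ is constructible, we may shrink $S$ so that $Y_s\to Y_t$ is surjective for every $t$. Likewise we may assume that the contraction maps $H_1(\Gamma_s)\to H_1(\Gamma_t)$ are defined and surjective. We may also assume that $P_s$ is a chart.

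On a family of log curves, the monodromy of bounded torsors and the pairing $(\,,)$ are compatible with generization [MW, §§3.3 and 4.9]. So restriction to $C$ defines a map of sheaves
$$\mathcal V\to\operatorname{Hom}(H_1(\Gamma_s),\mathbb G_{\log}/\mathbb G_m).$$
It is injective, because $H_1(\Gamma_s)\to H_1(\Gamma_t)\to H_t$ is surjective.

Its image at $t$ consists exactly of those $\mu:H_1(\Gamma_s)\to P_t^{gp}$ such that, for each $\gamma$, there are $y,y'\in Y_s$ with
$$(\gamma,ry)\le\mu(\gamma)\le(\gamma,ry')\quad\text{in }P_t^{gp}.$$
Indeed, by (3.1) at $t$, these inequalities force $\mu$ to factor through $H_t$. Since $Y_s\to Y_t$ is surjective, they are then exactly the condition $(Y_t)$.

By (3.1) at $s$, the same inequalities say that $\mu$ factors through $H_s$ and satisfies the condition $(Y_s)$. Therefore
$$\mathcal V=\operatorname{Hom}(H_s,\mathbb G_{\log}/\mathbb G_m)^{(Y_s)},$$
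and $\mathcal Y$ is the image of $Y_s$. So (8.1) is the exact sequence of the theorem.

The same surjections show that the nondegenerate quotient of the pairing at $t$ is $H_t\times Y_t\to P_t^{gp}$. Theorem C supplies the required $\phi$. ∎

### Proof of Corollary D

On strict $S$-schemes, (8.1) presents $A$ as a $G$-torsor over an étale algebraic space. So $A$ is smooth, with the stated component groups.

Let $V\to S$ be smooth and strict. We may work locally and assume that $V$ is noetherian. Then $X_V$ is log regular. By verticality, its trivial locus is $X_{V^\circ}$, where $V^\circ=V\times_SS^\circ$. By (LR), every rigidified line bundle on $X_{V^\circ}$ extends uniquely to a rigidified $\mathcal M$-torsor on $X_V$. The extension is bounded by Lemma 4.1. If the line bundle lies in $\operatorname{Pic}^0$, then the extension lies in $A$, because $A$ is closed in $\operatorname{LogPic}$ and $V^\circ$ is dense in $V$. Hence $A(V)=\operatorname{Pic}^0(V^\circ)$. ∎

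## References

- [Ac] P. Achinger, *Hodge symmetry for rigid varieties via log hard Lefschetz*, arXiv:2005.02246.
- [ACMW] D. Abramovich, Q. Chen, S. Marcus, J. Wise, *Boundedness of the space of stable logarithmic maps*, J. Eur. Math. Soc. 19 (2017).
- [BLR] S. Bosch, W. Lütkebohmert, M. Raynaud, *Néron Models*, Springer, 1990.
- [CS] J.-L. Colliot-Thélène, A. Skorobogatov, *The Brauer–Grothendieck Group*, Springer, 2021.
- [D+] H. Dell, X. Hu, P. Kennedy-Hunt, K. Manali Rahul, M. Schimpf, *Coherent sheaves in logarithmic geometry*, arXiv:2604.05053.
- [FC] G. Faltings, C.-L. Chai, *Degeneration of Abelian Varieties*, Springer, 1990.
- [FN1] T. Fujisawa, C. Nakayama, *Geometric polarized log Hodge structures with a base of log rank one*, arXiv:1811.08254.
- [FN2] T. Fujisawa, C. Nakayama, *Geometric polarized log Hodge structures for semistable families*, arXiv:2307.03961.
- [Ge] T. Geisser, *The affine part of the Picard scheme*, Compos. Math. 145 (2009).
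- [HL] U. Hartl, W. Lütkebohmert, *On rigid-analytic Picard varieties*, J. reine angew. Math. 528 (2000).
- [HMOP] D. Holmes, S. Molcho, G. Orecchia, T. Poiret, *Models of Jacobians of curves*, J. reine angew. Math. 801 (2023).
- [HR] J. Hall, D. Rydh, *Coherent Tannaka duality and algebraicity of Hom-stacks*, Algebra Number Theory 13 (2019).
- [Is] S. Ishiro, *Local log-regular rings vs. toric rings*, arXiv:2209.04828.
- [Ka] K. Kato, *Toric singularities*, Amer. J. Math. 116 (1994).
- [KK] J. Kollár, S. Kovács, *Log canonical singularities are Du Bois*, J. Amer. Math. Soc. 23 (2010).
- [KKN1] T. Kajiwara, K. Kato, C. Nakayama, *Analytic log Picard varieties*, Nagoya Math. J. 191 (2008).
- [KKN2] T. Kajiwara, K. Kato, C. Nakayama, *Logarithmic abelian varieties*, Nagoya Math. J. 189 (2008).
- [Kl] S. Kleiman, *The Picard scheme*, in Fundamental Algebraic Geometry, AMS, 2005.
- [Ko] J. Kollár, *Families of Varieties of General Type*, Cambridge, 2023.
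- [Li] S. Li, *On rigid varieties with projective reduction*, arXiv:1704.03109.
- [MW] S. Molcho, J. Wise, *The logarithmic Picard group and its tropicalization*, Compos. Math. 158 (2022).
- [Og] A. Ogus, *Lectures on Logarithmic Algebraic Geometry*, Cambridge, 2018.
- [Ol] M. Olsson, *Semistable degenerations and period spaces for polarized K3 surfaces*, Duke Math. J. 125 (2004).
- [SGA4] *Théorie des topos et cohomologie étale des schémas*, Tome 3, Lecture Notes in Math. 305.
- [SGA6] *Théorie des intersections et théorème de Riemann–Roch*, Lecture Notes in Math. 225.
- [Ts] T. Tsuji, *Saturated morphisms of logarithmic schemes*, Tunis. J. Math. 1 (2019).
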